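\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\T{{\mathbb T}}
\def\bH{{\mathbb H}}
\def\cT{{\mathcal T}}
\def\cD{{\mathcal D}}
\def\one{{\mathbf 1}}
\def\so{{\mathfrak{so}}}

\title{On strongly aperiodic tilings of hyperbolic spaces\\ with an invariant measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $n\geq 3$ we construct a finite set of tiles with matching rules in the hyperbolic space $\bH^n$ such that no tiling has a non-trivial symmetry, and such that the space of tilings carries a probability measure invariant under isometries. For $n=3$ and $n=4$ this measure can be made unique. The tiles come from subshifts of finite type on groups which fibre over $\Z$ in two ways. In particular, the fundamental group of every closed hyperbolic $3$-manifold has a strongly aperiodic subshift of finite type with an invariant probability measure.
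\end{abstract}

\section{Introduction}

Let $G$ be the group of orientation preserving isometries of the real hyperbolic space $\bH^n$. A \emph{tile set} is a finite family of compact convex polyhedra $P_i$ together with \emph{matching rules}: each facet of each $P_i$ comes with a finite list of pairs $(j,s)$, where $s\in G$ and $sP_j$ meets $P_i$ exactly along that facet. A \emph{tile} is a pair $(i,g)$ with $g\in G$. We think of it as the polyhedron $gP_i$ with a decoration. A \emph{tiling} is a set $T$ of tiles which cover $\bH^n$, have disjoint interiors, and obey the rules: for each $(i,g)\in T$ and each facet of $P_i$, the list of that facet contains a pair $(j,s)$ with $(j,gs)\in T$.

The group $G$ acts on the space $\Omega$ of all tilings. Assume $\Omega\neq\emptyset$. The tile set is \emph{weakly aperiodic} if no tiling has a cocompact stabiliser, and \emph{strongly aperiodic} if every tiling has trivial stabiliser.

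In Euclidean space, a non-empty tiling space always carries an invariant probability measure, and this measure gives frequencies to tiles and patches. In hyperbolic space, aperiodicity is usually obtained in a way that destroys frequencies. The tile of Penrose \cite{Pen} has one upper edge and two lower edges, and this imbalance forbids it to tile a closed surface. Block and Weinberger \cite{BW} and Margulis and Mozes \cite{MM} obtained many weakly aperiodic tile sets from similar imbalances.

Petite \cite{Pe} studied the statistics of the tilings of $\bH^2$ of finite affine type, of which the Penrose tiling is the model. He showed that the harmonic measures of their hulls are the measures invariant under the affine group, and that these hulls have no transverse invariant measure. He also produced hulls with any finite number of ergodic measures by colouring the rows of the Penrose tiling with a Toeplitz sequence. This colouring is not imposed by matching rules.

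Strongly aperiodic tile sets were found by Goodman-Strauss \cite{GS} in $\bH^2$. Their counterparts on groups were found by Cohen and Goodman-Strauss \cite{CG} for surface groups, and by Cohen, Goodman-Strauss and Rieck \cite{CGR} for all one-ended hyperbolic groups. These constructions are organised along horospheres with a common centre. Each tiling thus determines a point at infinity, which excludes a $G$-invariant probability measure (see Bowen and Radin \cite{BR}). In the other direction, Bowen, Holton, Radin and Sadun \cite{BHRS} obtained a weakly aperiodic tile set of $\bH^2$ with an invariant measure, by filling a packing of horoballs with Penrose tiles; see also \cite[Theorem 7.1]{Bo}.

This leaves open whether hyperbolic geometry has quasicrystals in the Euclidean sense: matching rules which forbid every symmetry and still allow frequencies. To our knowledge no example was known in any dimension. We prove:

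\begin{theo}\label{theo1}
For every $n\geq 3$ there is a strongly aperiodic tile set of $\bH^n$ whose space of tilings carries a $G$-invariant probability measure. For $n=3$ and $n=4$, the tile set can be chosen so that there is exactly one such measure.
\end{theo}

The quotient of $\Omega$ by the rotations around a point is then a compact space laminated by copies of $\bH^n$, and it has a transverse invariant measure, in contrast with the hulls of \cite{Pe}. Our method does not apply to $n=2$, and we leave that case open.

Theorem \ref{theo1} comes from a general criterion. A group of matrices is \emph{strongly irreducible} if none of its finite index subgroups preserves a proper non-zero subspace.

\begin{theo}\label{theo2}
Let $\Gamma$ be a group with the following two properties.
\begin{itemize}
\item[{\rm (F)}] There is a surjective morphism $(\chi,\psi):\Gamma\to\Z^2$ such that $\ker\chi$ and $\ker\psi$ are finitely generated.
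\item[{\rm (A)}] The group $\Gamma$ acts freely on some $\R^d$ by affine maps with integer coefficients.
\end{itemize}
Then $\Gamma$ has a strongly aperiodic subshift of finite type with an invariant probability measure. If the linear part of the action of $\ker\chi$ is strongly irreducible, this subshift has exactly one invariant probability measure.
\end{theo}

Up to finite index, these hypotheses hold for a large class of groups.

\begin{theo}\label{theo3}
Let $\Gamma$ be a finitely generated group which is not virtually cyclic and whose first $\ell^2$-Betti number vanishes. Assume that a finite index subgroup of $\Gamma$ embeds in a right-angled Artin group. Then $\Gamma$ has a strongly aperiodic subshift of finite type with an invariant probability measure.

If $\Gamma$ has finite index in an irreducible right-angled Coxeter group with at least five generators, the subshift can be chosen with exactly one invariant probability measure.
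\end{theo}

By Agol's theorem \cite{Ag2}, the first statement applies to the fundamental group of every closed hyperbolic $3$-manifold.

The construction has two layers. In the first, the fibres of $\chi$ and $\psi$ play the role of the rows in \cite{Pe}. They are coloured by two sequences, and local rules force both to be Toeplitz. The rules compare one sequence with all the shifts of the other, an idea due to Aanderaa and Lewis \cite{AL} (see also \cite{JV}). This removes all symmetries outside $\ker\chi$.

In the second layer we read the first sequence as the digits of an irrational number $\theta$. Multiplying the translation part of the action (A) by $\theta$ gives a free action on the torus $\T^d$. We write the orbits of $\ker\chi$ on this torus with digits and carries, in the spirit of Kari's tiles \cite{Ka}. The main point is that finitely many local rules force these orbits to be exact, because an error in one fibre of $\chi$ would produce a larger error in the next one. The invariant measure comes from Haar measure on the torus.

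In Section 2 we pass from subshifts to tilings and recall what we need about fibrations. Section 3 builds the first layer. Section 4 builds the second and proves Theorem \ref{theo2}. In Section 5 we provide the affine actions, which are those of Danciger, Gu\'eritaud and Kassel \cite{DGK}, and we deduce Theorems \ref{theo3} and \ref{theo1}.

\section{Background on tiling spaces}

\subsection{Subshifts of finite type}

Let $\Gamma$ be a finitely generated group and $A$ a finite alphabet. The group acts on $A^\Gamma$ by $(\gamma x)(g)=x(\gamma^{-1}g)$. A \emph{local rule} is a condition on the letters $(x(gf))_{f\in\Phi}$, for a fixed finite set $\Phi\subset\Gamma$, which is imposed at every $g\in\Gamma$. A \emph{subshift of finite type} (SFT) is the set of configurations obeying finitely many local rules. It is \emph{strongly aperiodic} if it is non-empty and $\Gamma$ acts freely on it. From now on, measures are probability measures unless otherwise stated.

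The following induction is standard (compare \cite{CP}).

\begin{lemm}\label{lemind}
Let $\Gamma_0$ be a normal subgroup of finite index in $\Gamma$, and $X$ a strongly aperiodic SFT on $\Gamma_0$. Then $\Gamma$ has a strongly aperiodic SFT whose invariant measures are in bijection with those of $X$.
\end{lemm}

\begin{proof}
Label each $g\in\Gamma$ with an element $p(g)\in\Gamma/\Gamma_0$, and require $p(gs)=p(g)s$ for the generators $s$ of $\Gamma$. Then $\{p=1\}$ is a coset $g_0\Gamma_0$. On this coset write letters obeying the rules of $X$, and write a blank elsewhere. This defines an SFT.

An element $\gamma$ which fixes a configuration preserves $p$, so it lies in $\Gamma_0$. Then $g_0^{-1}\gamma g_0$ fixes a point of $X$, so $\gamma=1$. The configurations with $p(1)=1$ form a copy of $X$, whose translates by coset representatives partition the SFT. Conditioning on this copy is the required bijection.
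\end{proof}

\subsection{From subshifts to tilings}

\begin{lemm}\label{lemtile}
Let $\Gamma$ be a torsion-free cocompact lattice of $G$, and $X$ a strongly aperiodic SFT on $\Gamma$. There is a strongly aperiodic tile set of $\bH^n$ such that the $G$-invariant measures on $\Omega$ are in bijection with the $\Gamma$-invariant measures on $X$.
\end{lemm}

\begin{proof}
Let $P$ be a Dirichlet polyhedron for $\Gamma$. The elements $s\in\Gamma$ such that $P\cap sP$ is a facet form a finite symmetric generating set. Replace each letter $x(g)$ by the pattern of $x$ on a large ball around $g$. After this recoding, $X$ is defined by rules of the form $(x(g),x(gs))\in R_s$, one for each generator $s$. Take one copy $P_i$ of $P$ for each letter $i$. Put $(j,s)$ in the list of the facet $P\cap sP$ of $P_i$ when $(i,j)\in R_s$.

For $g\in G$ and $x\in X$, the set $T(g,x)=\{(x(\gamma),g\gamma)\mid\gamma\in\Gamma\}$ is a tiling. Conversely, let a tiling contain a tile $(i,g)$. By induction on word length, it contains a tile $(x(\gamma),g\gamma)$ for every $\gamma\in\Gamma$. These tiles cover $\bH^n$, so there are no others, and the matching rules give $x\in X$.

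We have $T(g,x)=T(g',x')$ exactly when $(g',x')=(g\gamma^{-1},\gamma x)$ for some $\gamma\in\Gamma$. Thus $\Omega=(G\times X)/\Gamma$. The stabiliser of $T(g,x)$ is conjugate to that of $x$, hence trivial.

A $G$-invariant measure on $\Omega$ lifts to a left invariant Radon measure on $G\times X$, which is the product of a Haar measure and a measure $\mu$ on $X$. Since $G$ is unimodular, such a product descends to $\Omega$ if and only if $\mu$ is $\Gamma$-invariant.
\end{proof}

\subsection{Fibrations}

A \emph{fibration} of a group is a morphism onto $\Z$ with finitely generated kernel. We use three known results.
\begin{itemize}
\item Right-angled Artin groups and their subgroups are virtually residually finite rationally solvable, or RFRS \cite{Ag1}. An infinite finitely generated group which is virtually RFRS, and whose first $\ell^2$-Betti number vanishes, has a finite index subgroup with a fibration (Kielak \cite{Ki}).
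\item For a finitely generated group, the non-zero rational characters with finitely generated kernel form an open subset of the space of rational characters \cite{BNS}.
\item Right-angled Artin groups are residually torsion-free nilpotent \cite{DK}.
\end{itemize}

\begin{lemm}\label{lemfib}
A group $\Gamma$ as in Theorem \ref{theo3} has a normal subgroup $\Gamma_0$ of finite index which embeds in a right-angled Artin group and satisfies {\rm (F)}.
\end{lemm}

\begin{proof}
A fibration restricts, after rescaling, to a fibration of any finite index subgroup. So Kielak's theorem gives a normal finite index subgroup $\Gamma_0$ which embeds in a right-angled Artin group and has a fibration $\chi$.

Suppose that ${\rm Hom}(\Gamma_0,\Z)$ has rank one. Then every torsion-free nilpotent quotient of $\Gamma_0$ is cyclic. So $\Gamma_0$ is abelian and torsion-free, hence cyclic, which is excluded. There is therefore a character $\psi_0$ such that $(\chi,\psi_0)$ maps $\Gamma_0$ onto $\Z^2$. Put $\psi=\psi_0+m\chi$. The map $(\chi,\psi)$ is still onto, and $\psi/m$ tends to $\chi$ as $m\to\infty$. Hence $\ker\psi$ is finitely generated for large $m$.
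\end{proof}

\section{Toeplitz sequences along two fibrations}

\subsection{Comparing two sequences}

Let $F=\{1,2,3,4\}$, seen as the set of non-zero residues modulo $5$, and let $\sigma$ be the shift on $F^\Z$. A sequence $\alpha\in F^\Z$ is \emph{regular} of \emph{phase} $r\in\{0,\dots,4\}$ if
$$\alpha_k\equiv k-r \pmod 5\quad\text{whenever } k\not\equiv r\pmod 5 .$$
The positions $k\equiv r$ are its \emph{holes}, and $\alpha'=(\alpha_{r+5k})_k$ is its \emph{derived sequence}.

Given two different phases, any three consecutive positions contain one which is a hole for neither. So three consecutive terms of a regular sequence determine its phase. Call a word of length four \emph{admissible} if it occurs in a regular sequence. It follows that a sequence is regular if and only if all its subwords of length four are admissible.

Let $\cT$ be the set of sequences $\alpha$ such that $\alpha,\alpha',\alpha'',\dots$ are all regular. The successive phases are the digits of a $5$-adic integer $z(\alpha)\in\Z_5$. For every integer $k\neq z(\alpha)$, the term $\alpha_k$ is the lowest non-zero digit of $k-z(\alpha)$. Every $z\in\Z_5\setminus\Z$ comes from exactly one sequence of $\cT$, and $z(\sigma\alpha)=z(\alpha)-1$.

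No sequence of $\cT$ is eventually periodic. Indeed, suppose that $5^jp$ is an eventual period, with $p$ prime to $5$. The $j$-th derived sequence then agrees on a half-line with its shift by $p$. This is impossible, since that shift is regular with another phase.

For two sequences $\alpha,\beta$, let $[\alpha,\beta]$ be the sequence of pairs $(\alpha_k,\beta_k)$ from which the pairs with equal entries have been deleted. It may be finite or empty. For $i,j\in F$ define the \emph{block}
$$B(i,j)=(1,3)\,(2,4)\,(3,j)\,(4,1)\,(i,2),$$
where the third pair is deleted if $j=3$ and the last one is deleted if $i=2$. In a block, the pair $(1,3)$ occurs only at the beginning, and the pair $(4,1)$ occurs exactly once. So a concatenation of blocks can be cut into blocks in only one way, and each block determines $i$ and $j$. A word
$$B(i_1,j_1)\,B(i_2,j_2)\,B(i_3,j_3)\,B(i_4,j_4)\,(1,3)$$
is called \emph{bad} if $i_1i_2i_3i_4$ or $j_1j_2j_3j_4$ is not admissible. Bad words have length at most $21$.

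\begin{lemm}\label{lembad}
Two regular sequences $\alpha,\beta$ both belong to $\cT$ if and only if no bad word occurs in any of the sequences $[\sigma^x\alpha,\sigma^y\beta]$, for $x,y\in\Z$.
\end{lemm}

\begin{proof}
For regular sequences $\alpha,\beta$, let $e\in\Z/5\Z$ be the phase of $\alpha$ minus that of $\beta$. At each position which is a hole for neither sequence, $\beta_k-\alpha_k\equiv e$. Two cases are of special interest.
\begin{itemize}
\item[(a)] If $e=0$, then $[\alpha,\beta]=[\alpha',\beta']$.
\item[(b)] If $e=2$, then $[\alpha,\beta]$ is the concatenation of the blocks $B(\alpha'_k,\beta'_{k+k_0})$, $k\in\Z$, for some $k_0$.
\end{itemize}

Suppose that no bad word occurs. Applying (b) to suitable shifts, we see that all subwords of length four of $\alpha'$ and $\beta'$ are admissible. So $\alpha'$ and $\beta'$ are regular. By (a), each $[\sigma^{x'}\alpha',\sigma^{y'}\beta']$ is one of the sequences $[\sigma^x\alpha,\sigma^y\beta]$. Thus $\alpha',\beta'$ satisfy the same hypotheses as $\alpha,\beta$, and by induction $\alpha,\beta\in\cT$.

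Conversely, let $\alpha,\beta\in\cT$. As $\cT$ is shift invariant, it suffices to consider $[\alpha,\beta]$. If $z(\alpha)=z(\beta)$, this sequence has at most one term. Otherwise, after applying (a) finitely many times, we may assume $e\neq0$.

If $e=2$, no bad word occurs, by (b) and because $\alpha',\beta'$ are regular.

Assume $e\neq 0,2$. A bad word contains $13$ pairs whose second entry minus the first is $2$ modulo $5$, and at most $8$ other pairs. In $[\alpha,\beta]$ these $13$ pairs must come from holes, so $7$ of them come from holes of the same sequence. Between the first and the last of these $7$ holes, there are at least $18$ positions which are holes for neither sequence. They give $18$ pairs of difference $e$, none of which is deleted. This is a contradiction.
\end{proof}

\subsection{The local rules}

Let $\Gamma$ satisfy (F). Fix $t\in\Gamma$ with $\chi(t)=\psi(t)=1$, and fix finite generating sets of $\ker\chi$ and $\ker\psi$. A configuration assigns to each $g$ two letters $a(g),b(g)\in F$ and a \emph{memory} $m(g)$, which is a word of length $21$ in pairs of distinct letters. Let $X_0$ be the SFT defined by the following rules.
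\begin{itemize}
\item[(R1)] $a(gs)=a(g)$ for the generators $s$ of $\ker\chi$, and $b(gs)=b(g)$ for the generators $s$ of $\ker\psi$.
\item[(R2)] The words $a(g)a(gt)a(gt^2)a(gt^3)$ and $b(g)b(gt)b(gt^2)b(gt^3)$ are admissible.
\item[(R3)] If $a(g)=b(g)$, then $m(gt)=m(g)$. Otherwise $m(gt)$ is obtained from $m(g)$ by deleting its first pair and appending $(a(g),b(g))$. No memory contains a bad word.
\end{itemize}
By (R1) we can write $a(g)=a_{\chi(g)}$ and $b(g)=b_{\psi(g)}$, for two sequences still denoted by $a$ and $b$.

\begin{prop}\label{propbase}
In every configuration of $X_0$, the sequences $a$ and $b$ belong to $\cT$. The SFT $X_0$ has exactly one invariant measure $\mu_0$. For this measure, the pair $(z(a),z(b))$ determines the configuration almost surely.
\end{prop}

\begin{proof}
By (R2) both sequences are regular. Along the line $(gt^k)_{k\in\Z}$ one reads the pair of sequences $\sigma^{\chi(g)}a$, $\sigma^{\psi(g)}b$. A bad word in $[\sigma^{\chi(g)}a,\sigma^{\psi(g)}b]$ would appear in a memory just after being read, contrary to (R3). Since $(\chi,\psi)$ is onto, Lemma \ref{lembad} gives $a,b\in\cT$.

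The map $(z(a),z(b))$ from $X_0$ to $\Z_5^2$ is equivariant, where $\gamma$ acts on $\Z_5^2$ by the translation $(\chi(\gamma),\psi(\gamma))$. These translations are dense, so Haar measure is the only invariant measure on $\Z_5^2$.

Let $(z,z')\in\Z_5^2$ be such that none of $z$, $z'$, $z-z'$ belongs to $\Z$. This is an invariant condition which holds almost everywhere. There are unique $a,b\in\cT$ with $z(a)=z$ and $z(b)=z'$. Each sequence $[\sigma^xa,\sigma^yb]$ is bi-infinite, and contains no bad word by Lemma \ref{lembad}. So (R3) has exactly one solution: $m(g)$ consists of the last $21$ pairs of distinct letters read before $g$ on its line. Thus almost every point of $\Z_5^2$ has exactly one preimage in $X_0$, and this preimage is a Borel function of the point. The proposition follows.
\end{proof}

\section{Invariant measures and aperiodicity}

In this section $\Gamma$ satisfies (F) and (A), and $N=\ker\chi$. We use row vectors and the supremum norm. After composing with $g\mapsto g^{-1}$, the action (A) is a right action $v\mapsto vL(g)+\tau(g)$, where $L(g)\in{\rm GL}_d(\Z)$, $\tau(g)\in\Z^d$ and
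\begin{equation}\label{eqcoc}
L(gg')=L(g)L(g'),\qquad \tau(gg')=\tau(g)L(g')+\tau(g').
\end{equation}

\subsection{A free action on the torus}

For any real $\theta$, the maps $v\mapsto vL(g)+\theta\tau(g)$ define an action of $\Gamma$ on $\T^d=\R^d/\Z^d$. We call it the \emph{$\theta$-action}. The obstruction to fixed points used below is a version of the invariant of Margulis \cite{Ma}.

\begin{lemm}\label{lemfree}
If $\theta$ is irrational, the $\theta$-action is free.
\end{lemm}

\begin{proof}
Let $g\neq1$. Since $g$ has no fixed point in $\R^d$, the vector $\tau(g)$ is not in the rational subspace $\R^d(L(g)-I)$. So there is an integer column vector $\ell$ with $(L(g)-I)\ell=0$ and $\tau(g)\ell\neq0$. If $vL(g)+\theta\tau(g)-v\in\Z^d$, multiplying by $\ell$ gives $\theta\,\tau(g)\ell\in\Z$. This is impossible.
\end{proof}

\begin{lemm}\label{lemue}
Assume that $L(N)$ is strongly irreducible. Let $\theta$ be irrational and let $\Lambda$ be a finite index subgroup of $N$. Then Haar measure is the only measure on $\T^d$ invariant under the $\theta$-action of $\Lambda$.
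\end{lemm}

\begin{proof}
We use a theorem of Benoist and Quint \cite{BQ}: if a finitely supported measure on ${\rm SL}_d(\Z)$, $d\geq2$, generates a strongly irreducible semigroup, then Haar measure is its only non-atomic stationary measure on $\T^d$. Here $d\geq2$, because a group acting freely on $\R$ by integral affine maps is cyclic. The group $\Lambda$ is finitely generated, and it is infinite since $\psi(N)=\Z$. Passing to a subgroup of index at most two, we may assume $L(\Lambda)\subset{\rm SL}_d(\Z)$.

Let $\nu$ be an invariant measure. An atom would have a finite orbit, so $\nu$ is non-atomic by Lemma \ref{lemfree}. The law of the difference of two independent samples of $\nu$ is non-atomic and invariant under the linear action of $\Lambda$. Hence it is Haar measure. Its Fourier coefficients are $|\hat\nu|^2$, so $\nu$ is Haar measure too.
\end{proof}

\subsection{Digits and carries}

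Fix a finite symmetric generating set $S$ of $N$. For each $s\in S$, choose a word $w_s=s_1\cdots s_l$ in $S$ which represents $t^{-1}st$. For a function $f:\Gamma\times S\to\R^d$, set
\begin{equation}\label{eqword}
f(g,w_s)=\sum_{j=1}^{l} f(gs_1\cdots s_{j-1},s_j)\,L(s_{j+1}\cdots s_l).
\end{equation}
There is a constant $C$ such that $|f(g,w_s)L(t)^{-1}|\leq C\sup|f|$ for all $f$, $g$ and $s$.

For an integer $M$, put
$$E=M\,L(t),\qquad \cD=\Z^d\cap[0,1)^dE,\qquad K=[-\tfrac14,\tfrac54]^d .$$
The finite set $\cD$ of \emph{digits} is a system of representatives of $\Z^d/\Z^dE$. We fix $M>\max(C,5)$ so large that, for all $\delta\in\cD$ and $0\leq\theta\leq 4/(M-1)$, the map
\begin{equation}\label{eqback}
v\longmapsto (v+\delta)E^{-1}-\theta\,\tau(t)L(t)^{-1}
\end{equation}
is a $\frac12$-Lipschitz map from $K$ to $K$. This is possible because $\delta E^{-1}\in[0,1)^d$, while the two other terms are $O(1/M)$ on $K$.

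Given a configuration of $X_0$, define
$$\theta(g)=\sum_{j\geq0}a(gt^j)\,M^{-j-1}.$$
This number lies in $[0,4/(M-1)]$ and depends only on $\chi(g)$. It is irrational, since $a$ is not eventually periodic. Moreover
\begin{equation}\label{eqtheta}
M\theta(g)=a(g)+\theta(gt).
\end{equation}

Now take any function $\delta:\Gamma\to\cD$. Since the maps \eqref{eqback} are contractions of $K$, there is a unique function $U:\Gamma\to K$ such that
\begin{equation}\label{eqU}
U(g)E+M\theta(g)\tau(t)=U(gt)+\delta(g)\qquad(g\in\Gamma).
\end{equation}
The value $U(g)$ is a fixed continuous function of the letters $a(gt^j),\delta(gt^j)$, $j\geq0$. For $h\in N$, define the \emph{defect}
$$\Delta(g,h)=U(g)L(h)+\theta(g)\tau(h)-U(gh).$$
From \eqref{eqcoc} and $\theta(gh)=\theta(g)$ we get
\begin{equation}\label{eqDelta}
\Delta(g,hh')=\Delta(g,h)L(h')+\Delta(gh,h')\qquad(h,h'\in N).
\end{equation}
In particular, the number $\Delta(g,w_s)$ given by \eqref{eqword} equals $\Delta(g,t^{-1}st)$. There is a constant $C_0$ with $|\Delta(g,s)|\leq C_0$ for all configurations, all $g$ and all $s\in S$.

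\begin{lemm}\label{lemid}
For all $g\in\Gamma$ and $s\in S$,
$$\Delta(g,s)E+\delta(gs)=\delta(g)L(w_s)+a(g)\tau(w_s)+\Delta(gt,w_s).$$
\end{lemm}

\begin{proof}
Write $\theta=\theta(g)$ and $w=w_s$. We compute $U$ at the point $gst=gtw$ in two ways. First, by \eqref{eqU} and \eqref{eqcoc},
\begin{align*}
U(gst)&=\big(U(g)L(s)+\theta\tau(s)-\Delta(g,s)\big)E+M\theta\tau(t)-\delta(gs)\\
&=M\big(U(g)L(st)+\theta\tau(st)\big)-\Delta(g,s)E-\delta(gs).
\end{align*}
Next, using also \eqref{eqtheta},
\begin{align*}
U(gtw)&=\big(U(g)E+M\theta\tau(t)-\delta(g)\big)L(w)+\big(M\theta-a(g)\big)\tau(w)-\Delta(gt,w)\\
&=M\big(U(g)L(tw)+\theta\tau(tw)\big)-\delta(g)L(w)-a(g)\tau(w)-\Delta(gt,w).
\end{align*}
Since $st=tw$, comparing the two expressions gives the identity.
\end{proof}

We can now define the SFT $X$. A configuration consists of a configuration of $X_0$, digits $\delta(g)\in\cD$, and \emph{carries} $\kappa(g,s)\in\Z^d$, for $s\in S$, with $|\kappa(g,s)|\leq C_0$. There is one more rule:
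\begin{itemize}
\item[(R4)] $\kappa(g,s)E+\delta(gs)=\delta(g)L(w_s)+a(g)\tau(w_s)+\kappa(gt,w_s)$ for all $s\in S$.
\end{itemize}
Here $\kappa(gt,w_s)$ is given by \eqref{eqword}, so this is a local rule on a finite alphabet. The next proposition is the key step.

\begin{prop}\label{propexact}
Fix a configuration of $X_0$ and a function $\delta:\Gamma\to\cD$. There are carries satisfying {\rm (R4)} if and only if $\Delta(g,h)\in\Z^d$ for all $g\in\Gamma$ and $h\in N$. In that case the only solution is $\kappa(g,s)=\Delta(g,s)$.
\end{prop}

\begin{proof}
If the defects are integral, then $\kappa=\Delta$ is a solution by Lemma \ref{lemid}.

Conversely, let $\kappa$ be a solution. The function $\varepsilon=\kappa-\Delta$ on $\Gamma\times S$ is bounded. Subtracting the identity of Lemma \ref{lemid} from (R4) gives
$$\varepsilon(g,s)=\frac1M\,\varepsilon(gt,w_s)L(t)^{-1}.$$
Hence $\sup|\varepsilon|\leq (C/M)\sup|\varepsilon|$. As $M>C$, we get $\varepsilon=0$. So $\Delta(g,s)$ is integral for $s\in S$, and by \eqref{eqDelta} the same holds for all $h\in N$.
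\end{proof}

Consequently, for every configuration of $X$, the function $u=U \bmod\Z^d$ from $\Gamma$ to $\T^d$ satisfies, for $g\in\Gamma$ and $h\in N$,
\begin{equation}\label{equ}
u(gh)=u(g)L(h)+\theta(g)\tau(h),\qquad u(gt)=u(g)E+M\theta(g)\tau(t).
\end{equation}

\subsection{Proof of Theorem \ref{theo2}}

\noindent{\bf Stabilisers are trivial.}
Let $\gamma$ fix a configuration of $X$. The sequence $a$ is not periodic, so $\chi(\gamma)=0$ and $\gamma\in N$. The letters at $\gamma t^j$ and at $t^j$ agree for all $j$, so $u(\gamma)=u(1)$. By \eqref{equ}, the point $u(1)$ is fixed by $\gamma$ in the $\theta(1)$-action. Lemma \ref{lemfree} gives $\gamma=1$.

\medskip
\noindent{\bf A measure on the solutions of \eqref{equ}.}
Fix $a\in\cT$ and write $\theta_k=\theta(t^k)$. Let $Y_a$ be the set of functions $u:\Gamma\to\T^d$ satisfying \eqref{equ}. Such a function is determined by the points $v_k=u(t^k)$, $k\in\Z$, and these satisfy
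\begin{equation}\label{eqv}
v_{k+1}=v_kE+M\theta_k\tau(t).
\end{equation}

Conversely, given a solution of \eqref{eqv}, put $u(t^kh)=v_kL(h)+\theta_k\tau(h)$ for $h\in N$. The first relation of \eqref{equ} follows from \eqref{eqcoc}. For the second, let $w=t^{-1}ht$. Since $\theta_{k+1}\equiv M\theta_k$ modulo $1$, we have in $\T^d$
\begin{align*}
u(t^kht)&=v_{k+1}L(w)+\theta_{k+1}\tau(w)=Mv_kL(tw)+M\theta_k\tau(tw)\\
&=Mv_kL(ht)+M\theta_k\tau(ht)=u(t^kh)E+M\theta_k\tau(t).
\end{align*}
So $Y_a$ is identified with the set of solutions of \eqref{eqv}.

The affine maps in \eqref{eqv} preserve Haar measure, and each $v_k$ determines all later terms. By Kolmogorov's theorem there is a unique measure $\lambda_a$ on $Y_a$ for which every $v_k$ is Haar distributed. It is also the unique measure for which every $u(g)$ is Haar distributed. This second description shows that the family $(\lambda_a)$ is $\Gamma$-equivariant. It depends measurably on $a$. Choosing a configuration of $X_0$ with law $\mu_0$, and then $u$ with law $\lambda_a$, therefore defines a $\Gamma$-invariant measure $\bar\mu$ on such pairs.

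\medskip
\noindent{\bf Almost every solution has exactly one lift to $X$.}
Let $Q$ be the image of $(\frac14,\frac34)^d$ in $\T^d$. Each point of $Q$ has exactly one representative in $K$. Call $u\in Y_a$ \emph{good} if, for every $g\in\Gamma$, one has $u(gt^k)\in Q$ for infinitely many $k>0$. This is an invariant condition.

We claim that $\lambda_a$-almost every $u$ is good. Fix $g$. The point $v=u(g)$ is Haar distributed, and $u(gt^k)=vE^k+c_k$, where $c_k$ depends only on $a$, $g$ and $k$. For each non-zero integer column vector $\ell$, we have $|E^k\ell|\to\infty$. Testing on characters, we deduce that for every measurable $Z\subset\T^d$,
$${\rm Haar}\{v\in Z\mid vE^k+c_k\in Q\}\longrightarrow 2^{-d}\,{\rm Haar}(Z).$$
Apply this to the set $Z$ of points $v$ such that $vE^k+c_k\notin Q$ for all $k\geq k_0$. This set is null for every $k_0$, which proves the claim.

Let $u$ be good. We look for $U:\Gamma\to K$ lifting $u$, and $\delta:\Gamma\to\cD$, satisfying \eqref{eqU}. Suppose that a representative $U(gt)\in K$ of $u(gt)$ is given. For any representative $V$ of $u(g)$, the vector
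$$VE+M\theta(g)\tau(t)-U(gt)$$
is integral by \eqref{equ}. As $V$ varies, it runs once through a class modulo $\Z^dE$. So exactly one $V$ makes it a digit. This $V$ is the image of $U(gt)$ under a map \eqref{eqback}, so it lies in $K$.

Thus, along each line $(gt^k)_k$, the value of $U$ at one point determines $U$ and $\delta$ at all earlier points. At the points where $u\in Q$ there is only one possible value in $K$. The solutions obtained by going backwards from two such points therefore agree wherever both are defined. These points exist arbitrarily far along each line, so there is exactly one pair $(U,\delta)$. Its defects are integral by \eqref{equ}, and Proposition \ref{propexact} gives exactly one choice of carries.

We have shown that $\bar\mu$-almost every pair comes from exactly one configuration of $X$. This configuration is a Borel and equivariant function of the pair. So $\bar\mu$ lifts to an invariant measure on $X$, and this is its only lift. In particular $X$ is non-empty, hence strongly aperiodic. This proves the first statement.

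\medskip
\noindent{\bf Uniqueness.}
Assume that $L(N)$ is strongly irreducible, and let $\mu$ be any invariant measure on $X$. Its projection to $X_0$ is $\mu_0$.

For $r\geq1$, the group $N_r=\{h\in N\mid \psi(h)\in5^r\Z\}$ has finite index in $N$. It fixes $a$ and the class of $z(b)$ modulo $5^r$. By \eqref{equ}, the conditional law of $u(1)$ given these two data is almost surely invariant under the $\theta(1)$-action of $N_r$. By Lemma \ref{lemue} it is Haar measure.

Let $r\to\infty$ and use Proposition \ref{propbase}. We find that $u(1)$ is Haar distributed conditionally on the whole configuration of $X_0$. By invariance, the same holds for every $u(g)$. So the conditional law of $u$ is $\lambda_a$, and $\mu$ is a lift of $\bar\mu$. There is only one such lift, which ends the proof of Theorem \ref{theo2}. \qed

\section{Examples and proof of Theorems \ref{theo3} and \ref{theo1}}

\subsection{Affine actions of right-angled Coxeter groups}

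Let $W$ be a right-angled Coxeter group with generators $r_1,\dots,r_k$. Write $i\sim j$ when $r_i$ and $r_j$ do not commute, and let $J$ be the adjacency matrix of this graph. The group is \emph{irreducible} when the graph is connected. In this section vectors are columns.

For a parameter $q$, let $\rho_q(r_i)$ be the linear map of $\R^k$ which replaces the coordinate $v_i$ by
$$q\sum_{j\sim i}v_j-v_i$$
and leaves the other coordinates unchanged. It is the reflection along the basis vector $e_i$ for the symmetric form $H_q=2I-qJ$. This defines a representation $\rho_q:W\to{\rm GL}_k(\Z[q])$.

We denote by $\rho,H$ the values of $\rho_q,H_q$ at $q=8k+2$, and by $\rho',H'$ their derivatives at that point. By the Leibniz rule,
\begin{equation}\label{eqaff}
w\cdot Y=\big(\rho(w)Y+\rho'(w)\big)\rho(w)^{-1}
\end{equation}
is an action of $W$ on real $k\times k$ matrices by affine maps with integer coefficients.

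Actions of this form were introduced, and shown to be proper, by Danciger, Gu\'eritaud and Kassel \cite{DGK}. We give a direct proof of the part we need, for this integer value of the parameter.

\begin{prop}\label{propcox}
Assume that every $i$ has a neighbour $j\sim i$. Then the action \eqref{eqaff} has finite stabilisers, and $\|\rho(w)\|\to\infty$ as the length of $w$ tends to infinity.
\end{prop}

\begin{proof}
Put $q=y+3$. For polynomials in $y$, write $f\succeq f'$ if $f-f'$ has non-negative coefficients. Let $w$ be given by a reduced word of length $m$. Start from a vector $v\in[1,2]^k$ and apply the letters of $w$ one at a time.

We claim that all coordinates remain $\succeq1$, and that when $r_i$ is applied, the new $i$-th coordinate $v_i^+$ satisfies
\begin{equation}\label{eqgrow}
(y+3)\Sigma\ \succeq\ v_i^+\ \succeq\ (y+1)\Sigma,\qquad\text{where }\Sigma=\sum_{j\sim i}v_j .
\end{equation}
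We argue by induction on the number of letters. Since $v_i^+=(y+1)\Sigma+(2\Sigma-v_i)$, it suffices to check that $2\Sigma\succeq v_i$. If $r_i$ has not yet been applied, then $2\Sigma\succeq2\succeq v_i$. Otherwise, as the word is reduced, some $r_j$ with $j\sim i$ has been applied since the last $r_i$. Then \eqref{eqgrow}, at the last application of this $r_j$, gives $v_j\succeq(y+1)v_i\succeq v_i$. This proves the claim.

Let $\one=(1,\dots,1)$. If $|\xi|\leq1$, then $\frac12(3\cdot\one\pm\xi)\in[1,2]^k$, so these two vectors have positive images under $\rho(w)$. Therefore, for every $\xi\in\R^k$ and coordinate by coordinate,
\begin{equation}\label{eqdom}
|(\rho(w)\xi)_i|\leq 3\,|\xi|\,(\rho(w)\one)_i .
\end{equation}

Now start from $v=\one$. Attach a counter $D_i$ to each coordinate, initially $0$, and replace it by $1+\max_{j\sim i}D_j$ whenever $r_i$ is applied. By \eqref{eqgrow}, at every stage and for all real $y\geq0$,
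$$(y+1)^{D_i}\leq v_i(y)\leq\big(k(y+3)\big)^{D_i}.$$
Since the word is reduced, $D_i$ increases strictly at each application of $r_i$. So the largest final counter $D$ is at least $m/k$.

Let $f(y)$ be the sum of the coordinates of $\rho_{y+3}(w)\one$, and let $y_0=8k-1$, which corresponds to $q=8k+2$. Then
$$f(y_0)\geq(8k)^D,\qquad f(1)\leq k(4k)^D .$$
The first inequality shows that $\|\rho(w)\|\to\infty$. Since $f$ has non-negative coefficients, $x\mapsto\log f(e^x)$ is convex. Hence
\begin{equation}\label{eqlog}
\frac{y_0\,f'(y_0)}{f(y_0)}\ \geq\ \frac{\log f(y_0)-\log f(1)}{\log y_0}\ \geq\ \frac{(m/k)\log2-\log k}{\log y_0}.
\end{equation}

Suppose that $w\cdot Y=Y$. Then $\rho'(w)\one=Y\rho(w)\one-\rho(w)Y\one$. Summing the coordinates and using \eqref{eqdom}, we get $f'(y_0)\leq C_Yf(y_0)$, where $C_Y$ depends only on $Y$. By \eqref{eqlog} this bounds the length of $w$.
\end{proof}

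For uniqueness of the measure we restrict \eqref{eqaff} to an affine subspace. The Zariski density argument below follows Benoist and de la Harpe \cite{BH}.

\begin{prop}\label{propirr}
Assume that $W$ is irreducible and $k\geq5$. Then $W$ acts on some $\R^d$ by affine maps with integer coefficients and with finite stabilisers, so that the linear part of every infinite normal subgroup of a finite index subgroup of $W$ is strongly irreducible.
\end{prop}

\begin{proof}
The form $H$ is non-degenerate, because $2/q$ is not an algebraic integer and so is not an eigenvalue of $J$. Differentiate the identity $\rho_q(w)^TH_q\,\rho_q(w)=H_q$. For $Z=w\cdot Y$, this gives
$$Z^TH+HZ+H'=\big(\rho(w)^{-1}\big)^T\,\big(Y^TH+HY+H'\big)\,\rho(w)^{-1}.$$
So the affine subspace $\{Y\mid Y^TH+HY+H'=0\}$ is invariant. Its direction is the Lie algebra $\so(H)$, and it contains the rational point $Y_0=-\frac12H^{-1}H'$.

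Choose an integer $p>0$ with $pY_0$ integral. In the coordinate $p(Y-Y_0)$, we obtain an action on $\so(H)$ which preserves the lattice of integer matrices of $\so(H)$. Its linear part is ${\rm Ad}\,\rho$, and its stabilisers are finite by Proposition \ref{propcox}.

Identify $\so(H)$ with $\Lambda^2\R^k$, and let $\mathfrak h\subset\so(H)$ be the Lie algebra of the Zariski closure of $\rho(W)$. If $i\sim j$, the plane spanned by $e_i,e_j$ is non-degenerate. The element $\rho(r_ir_j)$ has infinite order on this plane and is the identity on its orthogonal complement. So $e_i\wedge e_j\in\mathfrak h$.

Next let $i$ and $l$ be at distance at least $2$ in the graph, and let $j\sim l$ be closer to $i$. Then
$$\rho(r_l)(e_i\wedge e_j)=e_i\wedge e_j+q\,e_i\wedge e_l .$$
By induction on the distance, every $e_i\wedge e_l$ lies in $\mathfrak h$. Thus $\mathfrak h=\so(H)$, which is simple because $k\geq5$.

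Let $N$ be an infinite normal subgroup of a finite index subgroup of $W$. The Lie algebra of the Zariski closure of $\rho(N)$ is an ideal of $\so(H)$. It is non-zero, since $\rho(N)$ is infinite by Proposition \ref{propcox}. So it equals $\so(H)$. A subspace of $\so(H)$ invariant under a finite index subgroup of $N$ is then an ideal, hence zero or everything.
\end{proof}

\subsection{Groups and tilings}

\begin{proof}[Proof of Theorem \ref{theo3}]
Let $\Gamma_0$ be given by Lemma \ref{lemfib}. It satisfies (F) and embeds in a right-angled Artin group. So it is torsion-free, and it embeds in a right-angled Coxeter group $W$ \cite{DJ}. By adding to $W$ a generator which commutes with none of the others, we may assume that every generator has a neighbour.

By Proposition \ref{propcox}, the restriction of \eqref{eqaff} to $\Gamma_0$ has finite, hence trivial, stabilisers. So $\Gamma_0$ satisfies (A). Theorem \ref{theo2} and Lemma \ref{lemind} give the first statement.

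For the second statement, use instead the action of Proposition \ref{propirr} for the given Coxeter group. The subgroup $\ker\chi$ is infinite and normal in $\Gamma_0$, so its linear part is strongly irreducible. Theorem \ref{theo2} and Lemma \ref{lemind} now give a unique invariant measure.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo1}]
For $n\geq3$, the first $\ell^2$-Betti number of a cocompact lattice of $G$ vanishes \cite{Do}. The standard cocompact arithmetic lattices, such as the one defined by the quadratic form $x_1^2+\dots+x_n^2-\sqrt2\,x_0^2$ over $\Z[\sqrt2]$, have finite index subgroups which embed in right-angled Artin groups \cite{BHW,HW2}. Let $\Gamma\subset G$ be such a subgroup; it is torsion-free. By Theorem \ref{theo3} it has a strongly aperiodic SFT with an invariant measure. Lemma \ref{lemtile} turns this SFT into the required tile set.

For $n=3$, let $W$ be the reflection group of the compact right-angled dodecahedron. For $n=4$, take that of the compact right-angled $120$-cell. These are irreducible right-angled Coxeter groups with $12$ and $120$ generators, and they have finite index subgroups which embed in right-angled Artin groups \cite{HW1}. Let $\Gamma$ be such a subgroup contained in $G$. By the second statement of Theorem \ref{theo3}, it has a strongly aperiodic SFT with exactly one invariant measure. Lemma \ref{lemtile} concludes the proof.
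\end{proof}

\begin{rem}
Finite generation of $\ker\chi$ is used twice. It makes the constancy of $a$ along the fibres a local rule, and it gives the bounded expansion $C$ that the factor $M$ overcomes in Proposition \ref{propexact}. A hyperbolic surface group has no fibration, even virtually. This is why the argument says nothing about $\bH^2$.
\end{rem}

\end{document}
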